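# The Fejér–Lebesgue theorem on arbitrary Vilenkin groups, for scalar and operator-valued functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Cesàro means of any order $\alpha>0$ of operator-valued Vilenkin–Fourier series satisfy the maximal weak $(1,1)$ and strong $(p,p)$ inequalities, $1<p<\infty$, on every Vilenkin group. The constants do not depend on the generating sequence. This answers a question of Jiao, Luo, Zhao and Zhou. The scalar case with $\alpha=1$ settles the problem of almost everywhere convergence of Fejér means of integrable functions on unbounded Vilenkin groups.

## 1. Introduction

Let $m=(m_k)_{k\ge0}$ be any sequence of integers $m_k\ge2$. Put $M_0=1$, $M_{k+1}=m_kM_k$, and let $G=\prod_k\mathbb Z_{m_k}$ carry its Haar probability measure. For $j=\sum_k j_kM_k$ with $0\le j_k<m_k$, put
$$\psi_j=\prod_k r_k^{j_k},\qquad r_k(x)=u_k(x_0,\dots,x_{k-1})\,e^{2\pi ix_k/m_k},\tag{1}$$
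where the $u_k$ are arbitrary unimodular functions. The choice $u_k=1$ gives the Vilenkin system. Other choices give the characters of the $m$-adic integers, and of every infinite compact metrizable totally disconnected abelian group (see Section 7).

Let $(\mathcal M,\tau)$ be a semifinite von Neumann algebra, and let $\mathcal N=L_\infty(G)\bar\otimes\mathcal M$ with trace $\operatorname{Tr}=\int\otimes\,\tau$. With $A_k^\alpha=\binom{k+\alpha}{k}$, the Cesàro means are
$$\sigma_n^\alpha f=\sum_{j<n}\frac{A^\alpha_{n-1-j}}{A^\alpha_{n-1}}\,\widehat f(j)\psi_j,\qquad \widehat f(j)=\int_G f\,\overline{\psi_j}.$$
The Fejér means are $\sigma_n^1$.

### Previous results

For scalar $f\in L_1$ and bounded $m$, the convergence $\sigma^1_nf\to f$ a.e. and the weak $(1,1)$ inequality are due to Fine and Schipp (Walsh system), Pál and Simon (Vilenkin systems), and Gát (Vilenkin-like systems).

For unbounded $m$, Price [15] showed that the Fejér kernels are unbounded in $L_1$. Gát [6] calls pointwise convergence in this case one of the most celebrated problems of dyadic harmonic analysis. The best results I know give a.e. convergence of the Fejér means:

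- for $f\in L_p$ with $p>1$ (Gát [4]);
- for $f\in L_1$ along $n=M_k$ (Gát [5]), and along $n=a_kM_k$ with $(a_k)$ bounded (Memić [13]);
- for $f\in L_1$ along the full sequence, on "rarely unbounded" groups (Gát [7]).

Jiao, Luo, Zhao and Zhou [1, Theorems 1.1 and 1.3] proved the noncommutative maximal inequalities for $\alpha=1$ and **bounded** $m$, both on $\mathcal N$ and on the hyperfinite $\mathrm{II}_1$ factor. They ask about unbounded Vilenkin systems, and note that the weak $(1,1)$ inequality is then a long-standing open problem even for scalar functions.

For unbounded $m$, Hong and Zhao [9] and Chen and Hong [2] recently extended Young's estimates [18] for partial sums to operator-valued and UMD-valued functions. Those are uniform bounds for individual operators, not maximal inequalities.

### New results

Recall that $x_n\to x$ *bilaterally almost uniformly* (b.a.u.) if for each $\varepsilon>0$ there is a projection $e$ with $\operatorname{Tr}(1-e)<\varepsilon$ and $\|e(x_n-x)e\|_\infty\to0$. The convergence is *almost uniform* (a.u.) if one can arrange $\|(x_n-x)e\|_\infty\to0$.

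**Theorem 1.** Let $\alpha>0$. The following hold for every $m$, every system (1) and every $\mathcal M$, with constants depending only on their subscripts.

**(a)** For $f\in L_1(\mathcal N)$ and $\lambda>0$ there is a projection $e\in\mathcal N$ with
$$\sup_{n\ge1}\|e(\sigma_n^\alpha f)e\|_\infty\le\lambda,\qquad \operatorname{Tr}(1-e)\le C_\alpha\|f\|_1/\lambda .$$

**(b)** For $1<p<\infty$, $\ \|(\sigma_n^\alpha f)_{n\ge1}\|_{L_p(\mathcal N;\ell_\infty)}\le C_{\alpha,p}\|f\|_p$.

**(c)** If $f\in L_p(\mathcal N)$ and $1\le p<\infty$, then $\sigma_n^\alpha f\to f$ b.a.u. For $p=2$ the convergence is a.u.

**Corollary 2.** On every Vilenkin group, for every $\alpha>0$ and every scalar $f\in L_1(G)$,
$$\big|\{\sup_n|\sigma_n^\alpha f|>\lambda\}\big|\le C_\alpha\|f\|_1/\lambda,\qquad \sigma_n^\alpha f\to f\quad\text{a.e.}$$

**Corollary 3.** Suppose that $(\psi_j)$ is the character system of a compact abelian group $K$, and let $\beta$ be a continuous trace-preserving action of $K$ on $\mathcal M$. Then (a)–(c) hold on $\mathcal M$ for the Cesàro means of
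$$x\sim\sum_j\int_K\beta_g(x)\overline{\psi_j(g)}\,dg.$$
In particular they hold for the noncommutative Vilenkin system of the hyperfinite $\mathrm{II}_1$ factor, for every $m$.

Section 8 shows that $\alpha=0$ and $p=\infty$ cannot be included. It also shows that boundedness of $m$ cannot be dropped for the whole class of Vilenkin-like systems of [1].

The proof expands the multiplier one digit at a time. Each digit contributes a discrete Hilbert transform, coupled to $s$ further digits. We bound this term with exponential decay in $s$. A martingale argument then combines the different digits at a cost linear in $s$.

## 2. Notation and tools

Constants implied by $\lesssim$ depend only on $\alpha$ and on any displayed subscripts.

### Multipliers

Let $\mathcal N_t$ be the subalgebra of functions of $x_0,\dots,x_{t-1}$. Let $E_t$ be the conditional expectation onto it, and put $d_t=E_{t+1}-E_t$. Averaging in the coordinate of the highest differing digit gives
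$$E_t(\psi_{kM_t}\overline{\psi_{k'M_t}})=\delta_{kk'}.\tag{2}$$
Hence $(\psi_j)$ is an orthonormal basis, and $E_t$ is the multiplier with symbol $1_{j<M_t}$.

Every polynomial can be written $g=\sum_kg_k\psi_{kM_t}$ with $\mathcal N_t$-measurable $g_k$. By (2),
$$E_t|g|^2=\sum_k|g_k|^2,\qquad E_t|g^*|^2=\sum_k|g_k^*|^2.\tag{3}$$
A multiplier whose symbol depends only on $\lfloor j/M_t\rfloor$ multiplies each $g_k$ by a scalar. It is therefore an $\mathcal N_t$-bimodule map.

When $t$ is fixed, write
$$h(j)=\lfloor j/M_{t+1}\rfloor,\qquad \xi(j)=j_t/m_t,\qquad \chi_h=\psi_{hM_{t+1}}.$$
For $l\in\mathbb Z$, let $U_t^lf$ be $E_{t+1}f$ with $x_t$ replaced by $x_t+l$. By (1) and (2),
$$f\mapsto\chi_hU_t^l(\overline{\chi_h}f)\quad\text{has symbol}\quad 1_{h(j)=h}\,e^{2\pi il\xi(j)}.\tag{4}$$

### Maximal norms

For $a\ge0$, write $x\prec a$ if $\operatorname{Re}(\zeta x)\le a$ for all complex $|\zeta|\le1$. This relation has three elementary properties:

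- $x\prec\langle x\rangle:=|\operatorname{Re}x|+|\operatorname{Im}x|$.
- If $x\prec a$, then $\|exe\|_\infty\le2\|eae\|_\infty$ for every projection $e$.
- If $x_i\prec a_i$, and $|\kappa_i|\le\kappa_i'$ are bounded scalar functions on $G$, then $\sum\kappa_ix_i\prec\sum\kappa_i'a_i$.

Put
$$\|(x_i)\|_{p,\max}=\inf\{\|a\|_p:x_i\prec a\text{ for all }i\}.$$
By the description of self-adjoint families in [12, §2], this is within a factor $2$ of the $L_p(\mathcal N;\ell_\infty)$ norm. The latter norm is the supremum of its values on finite subfamilies.

Since $a_k\le(\sum_l a_l^p)^{1/p}$ for positive $a_l$, any families $\mathcal X_k$ satisfy
$$\Big\|\bigcup_k\mathcal X_k\Big\|_{p,\max}^p\le\sum_k\|\mathcal X_k\|_{p,\max}^p.\tag{5}$$

For a family $\mathcal T$ of linear maps, let $W_p(\mathcal T)$ be the infimum of the constants $K$ with the following property. For all $f\in L_p$ and $\lambda>0$, some projection $e$ satisfies
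$$\sup_{T\in\mathcal T}\|e(Tf)e\|_\infty\le\lambda,\qquad\operatorname{Tr}(1-e)\le(K\|f\|_p/\lambda)^p.$$
Up to absolute constants it suffices to test positive $f$, and a strong maximal bound implies a bound for $W_p$. Intersecting projections shows that $W_1$ is subadditive under unions.

### Results used without proof

**(T1) Cuculescu [3].** Let $(f_k)_{k\ge0}$ be the martingale of a positive $f\in L_1$, and let $\lambda>0$. There are decreasing adapted projections $q_k$, with $q_{-1}=1$, such that $q_k$ commutes with $q_{k-1}f_kq_{k-1}$, $q_kf_kq_k\le\lambda$, and $\operatorname{Tr}(1-\bigwedge q_k)\le\|f\|_1/\lambda$.

**(T2) Doob's inequality [10].** The conditional expectations of a filtration satisfy the strong maximal inequality for $1<p<\infty$.

**(T3) Ergodic averages [17, 12].** The one-sided, and hence the symmetric, ergodic averages of a trace-preserving automorphism have $W_1$ and $W_2$ bounded by absolute constants.

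**(T4) Interpolation [12].** The spaces $L_p(\mathcal N;\ell_\infty)$ form a complex interpolation scale. A sequence of positive linear $L_\infty$-contractions with $W_1\le K$ satisfies the strong maximal inequality for $1<p<\infty$, with a constant depending only on $K$ and $p$.

**(T5) Burkholder's inequality [11].** Let $1<p\le2$, and let $(z_k)$ be a finite martingale difference sequence, indexed so that $\mathcal E_kz_k=0$ and $\mathcal E_{k+1}z_k=z_k$. Up to constants depending on $p$, the norm $\|\sum z_k\|_p$ is the infimum of
$$\Big(\sum\|a_k\|_p^p\Big)^{1/p}+\Big\|\Big(\sum\mathcal E_k|b_k|^2\Big)^{1/2}\Big\|_p+\Big\|\Big(\sum\mathcal E_k|c_k^*|^2\Big)^{1/2}\Big\|_p$$
over decompositions $z_k=a_k+b_k+c_k$ into martingale difference sequences.

**(T6) Hong–Lai–Xu [8, Theorem 1.3(ii)].** For every semifinite $\mathcal B$, the truncated Hilbert transforms $T_\varepsilon g(x)=\int_{|v|>\varepsilon}g(x+v)\,dv/v$ on $L_\infty(\mathbb R)\bar\otimes\mathcal B$ have $W_1$ bounded by an absolute constant.

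If $\varepsilon_i$ are independent random signs, then
$$\|(x_i)\|_{p,\max}\lesssim_p\Big(\mathbb E\Big\|\sum\varepsilon_ix_i\Big\|_p^p\Big)^{1/p},\qquad1<p<\infty.\tag{6}$$
Indeed, (T2) gives a majorant $a(\omega)$ of the differences $\varepsilon_i(\omega)x_i$. For each $\omega$, $a(\omega)$ also majorizes all the $x_i$.

## 3. Two weak type lemmas

The first lemma uses a form of the Gundy decomposition of Parcet and Randrianantoanina [14]. It requires no regularity of the filtration.

**Lemma 4.** Let $t_0<t_1<\cdots$ and $\Delta_k=E_{t_{k+1}}-E_{t_k}$. Let $\mathcal T_k$ be a family of $\mathcal N_{t_k}$-bimodule maps $T$ with $T=T\Delta_k$. If $W_1(\mathcal T_k),W_2(\mathcal T_k)\le K$ for all $k$, then $W_1(\bigcup_k\mathcal T_k)\lesssim K$.

*Proof.* Let $f\ge0$ and apply (T1) to $f_k=E_{t_k}f$. Put $p_k=q_{k-1}-q_k$, $q=\bigwedge q_k$ and $z_k=q_kf_kq_k$. Then $0\le z_k\le\lambda$ and
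$$q_kf_{k+1}q_k=z_{k+1}+p_{k+1}f_{k+1}p_{k+1}.\tag{7}$$
Thus $q_k(\Delta_kf)q_k=a_k+b_k$, where
$$a_k=q_{k+1}(z_{k+1}-z_k)q_{k+1},\qquad b_k=p_{k+1}f_{k+1}p_{k+1}-p_{k+1}z_k-q_{k+1}z_kp_{k+1}.$$
We have $\|b_k\|_1\le\operatorname{Tr}(p_{k+1}f)+2\lambda\operatorname{Tr}p_{k+1}$, so $\sum\|b_k\|_1\le3\|f\|_1$.

The image of (7) under $E_{t_k}$ is $z_k$. Hence
$$\begin{aligned}\|a_k\|_2^2\le\|z_{k+1}-z_k\|_2^2&=\|z_{k+1}\|_2^2-\|z_k\|_2^2+2\operatorname{Tr}(z_kp_{k+1}f_{k+1}p_{k+1})\\&\le\|z_{k+1}\|_2^2-\|z_k\|_2^2+2\lambda\operatorname{Tr}(p_{k+1}f).\end{aligned}$$
Since $\|z_k\|_2^2\le\lambda\|f\|_1$, summing gives $\sum\|a_k\|_2^2\le3\lambda\|f\|_1$.

For $T\in\mathcal T_k$, the bimodule property gives $q(Tf)q=q(Ta_k+Tb_k)q$. Apply the $W_2$ bound to $a_k$ and the $W_1$ bound to $b_k$, both at level $2K\lambda$. Let $e$ be the intersection of $q$ and all the resulting projections. Then $\|e(Tf)e\|_\infty\le4K\lambda$ for every $T$, and $\operatorname{Tr}(1-e)\le7\|f\|_1/\lambda$. ∎

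Part (i) of the next lemma is an operator form of the log-convexity of weak $L_1$, due to Stein and Weiss [16].

**Lemma 5.** (i) Let $(a_i)_{i\in I}$ be a finite family of positive elements of $L_{1,\infty}(\mathcal N)$, and let $\lambda>0$. There is a projection $e$ with $e(\sum a_i)e\le\lambda$ and
$$\lambda\operatorname{Tr}(1-e)\lesssim\log(2|I|)\sum\|a_i\|_{1,\infty}.$$

(ii) Let $a\ge0$ be $\mathcal N_{t+1}$-measurable. Let $\kappa\ge0$ be a bounded scalar function with $E_{t+1}\kappa^2\le\eta^2$ for a constant $\eta>0$. Then $\|\kappa a\|_{1,\infty}\le3\eta\|a\|_{1,\infty}$.

*Proof.* (i) Split the spectrum of each $a_i$ at $\lambda/(2|I|)$ and at $\lambda$. The low parts have sum at most $\lambda/2$. The supports of the high parts have total trace at most $\sum\|a_i\|_{1,\infty}/\lambda$. Integrating distribution functions shows that the sum $b$ of the middle parts satisfies
$$\|b\|_1\le(1+\log(2|I|))\sum\|a_i\|_{1,\infty}.$$
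Take for $e$ the intersection of $1_{[0,\lambda/2]}(b)$ and the kernels of the high parts.

(ii) The operators $\kappa$ and $a$ commute. Therefore
$$\operatorname{Tr}1_{(\lambda,\infty)}(\kappa a)\le\operatorname{Tr}1_{(\lambda/\eta,\infty)}(a)+\frac{\eta^2}{\lambda^2}\operatorname{Tr}\big(a^21_{[0,\lambda/\eta]}(a)\big)\le\frac{3\eta}{\lambda}\|a\|_{1,\infty}.\qquad∎$$

## 4. Averages and Hilbert transforms in one digit

For integers $t,L\ge0$, put
$$B_{t,L}=\frac1{2L+1}\sum_{|l|\le L}U_t^l.$$
Call an integral operator with scalar kernel **$K$-controlled** if the modulus of its kernel is at most the kernel of some $\sum c_{t,L}B_{t,L}$, where $c_{t,L}\ge0$ and $\sum c_{t,L}\le K$. "Controlled" means $K$-controlled with $K\lesssim1$.

Suppose that $\omega\ge0$ is even, summable and nonincreasing in $|l|$. Then $\omega=\sum_L(\omega(L)-\omega(L+1))1_{[-L,L]}$, so $\sum_l\omega(l)U_t^l$ is $\|\omega\|_1$-controlled. Also $E_t=m_t^{-1}\sum_{0\le l<m_t}U_t^l$ is $2$-controlled.

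**Lemma 6.** The family $\mathcal C$ of all $1$-controlled operators has $W_1(\mathcal C)\lesssim1$, and $\|(Cf)_{C\in\mathcal C}\|_{p,\max}\lesssim_p\|f\|_p$ for $1<p<\infty$. Moreover, for $f\in L_2$ and $\lambda>0$, some projection $e$ satisfies
$$\sup_{C\in\mathcal C}\|(Cf)e\|_\infty\le\lambda,\qquad\operatorname{Tr}(1-e)\lesssim\|f\|_2^2/\lambda^2.\tag{8}$$

*Proof.* We have $B_{t,L}=E_t+B_{t,L}d_t$. By (T1), (T3) and Lemma 4, the family $(B_{t,L})_{t,L}$ has $W_1\lesssim1$. By (T4) it satisfies the strong bounds.

For $f\ge0$ we have $Cf\prec\sum c_{t,L}B_{t,L}f$, which gives the first two claims. For general $f$, operator convexity of $z\mapsto z^*z$ gives $|Cf|^2\le\sum c_{t,L}B_{t,L}(|f|^2)$. The weak bound for $|f|^2$ at level $\lambda^2$ now gives (8). ∎

Define
$$H_{t,L}=\lim_{N\to\infty}\sum_{L<|l|\le N}\frac{U_t^l}{2\pi il},\qquad X_t=\tfrac12d_t-H_{t,0},\qquad H=\sum_tH_{t,0}.$$
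Since $\sum_{l\ge1}\sin(2\pi l\xi)/(\pi l)=\frac12-\xi$ on $(0,1)$, the symbol of $X_t$ is $1_{h(j)=0}\,\xi(j)$. Each $H_{t,L}$ is an $\mathcal N_t$-bimodule map, and $H_{t,L}=H_{t,L}d_t$.

**Lemma 7.**

(i) $W_1(\{H_{t,L}:t,L\ge0\})\lesssim1$.

(ii) $\|X_tf\|_{1,\infty}\lesssim\|f\|_1$, and $\|X_tf\|_p\le C_p\|f\|_p$ for $1<p<\infty$. Here $C_p\lesssim(p-1)^{-1}$ for $p\le3/2$.

(iii) $\|Hf\|_p\lesssim_p\|f\|_p$ for $1<p<\infty$.

(iv) $H_{t,L}=C+C'H$, with controlled operators $C,C'$ depending on $t$ and $L$.

*Proof.* Put $D=L+1$ and $\omega_D(l)=D/(D+|l|)^2$, so that $\|\omega_D\|_1\le3$.

*Step 1: weak type for fixed $t$, by Calderón transference.* In this step write $m=m_t$.

Let $L\ge m$. The terms of $2\pi iH_{t,L}$ in one residue class modulo $m$ have total coefficient
$$\sum_{k\ge0}\Big(\frac1{a+km}-\frac1{b+km}\Big)$$
for some $a,b\in(L,L+m]$. This has modulus at most $1/m$, by comparison with a telescoping series. So $H_{t,L}$ is controlled for $L\ge m$.

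Now let $L<m$. View $E_{t+1}f$ as an $m$-periodic sequence $a(k)\in L_1(\mathcal N_t)$, and put $g(x)=a(\lfloor x\rfloor)1_{[-m,2m)}(x)$. Then $\|g\|_1\le3m\|f\|_1$. For $0\le k<m$ and $0<\theta<1$,
$$T_Dg(k+\theta)=\sum_lb(l)\,a(k+l),\qquad b(l)=1_{-m\le k+l<2m}\int_{l-\theta}^{l+1-\theta}1_{|v|>D}\,\frac{dv}v.$$
The coefficients satisfy:

- $|b(l)|\le1/D$ for $|l|\le D$;
- $|b(l)-1/l|\le2/l^2$ for $D<|l|\le m$;
- $|b(l)|\le m^{-1}1_{|l|\le2m}$ for $|l|>m$.

Since $H_{t,m}$ is controlled, the map $f\mapsto(T_Dg(k+\theta))_{0\le k<m}$ differs from $2\pi iH_{t,L}$ by a controlled operator, uniformly in $\theta$.

Let $e$ be the projection given by (T6) for $g$ at level $\lambda$. Since $1-e$ has finite trace, it is a Bochner integrable $L_1(\mathcal N_t)$-valued function and can be evaluated almost everywhere. Choose $\theta$ such that $\|(e\,T_Dg\,e)(k+\theta)\|_\infty\le\lambda$ for all $0\le k,L<m$, and
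$$\frac1m\sum_{k=0}^{m-1}\operatorname{Tr}(1-e(k+\theta))\lesssim\|f\|_1/\lambda.$$
Then $(e(k+\theta))_k$ is a projection in $\mathcal N_{t+1}$. Together with Lemma 6, it gives $W_1(\{H_{t,L}\}_L)\lesssim1$.

*Step 2: proof of (ii) and (iii).* If $\|eze\|_\infty\le\lambda$, then $\operatorname{Tr}1_{(\lambda,\infty)}(|z|)\le2\operatorname{Tr}(1-e)$. So Step 1 gives the weak bound for $X_t$. Since $X_t$ is an $L_2$-contraction with real symbol, linear Marcinkiewicz interpolation and duality give (ii).

For $1<p\le2$ and a polynomial $f$, decompose $(d_tf)$ by (T5), and apply $H_{t,0}$ to the $t$-th terms. The first quantity in (T5) grows by a bounded factor, by (ii). The other two do not grow, by (3). This proves (iii) for $p\le2$, and duality gives the rest.

*Step 3: a Cotlar identity.* Let $\Lambda(l)=D^{-2}(D-|l|)_+$, and let $F=\sum\Lambda(l)U_t^l$, which is $1$-controlled. Put $k_0(l)=1/l$ for $l\ne0$ and $k_0(0)=0$.

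For $|l|\ge2D$ we have $|\Lambda*k_0(l)-1/l|\le2D/l^2$. For $|l|<2D$,
$$|\Lambda*k_0(l)|\le\sum_{1\le j<3D}\frac{|\Lambda(l-j)-\Lambda(l+j)|}j\le\frac6D.$$
Thus $|\Lambda*k_0-k_01_{|\cdot|>L}|\lesssim\omega_D$. It follows that $H_{t,L}-FH_{t,0}$ is controlled. Since $FH_{t,0}=Fd_tH=(F-E_t)H$, we obtain (iv).

Finally, (iii), (iv) and Lemma 6 give $W_2(\{H_{t,L}\}_L)\lesssim1$. Step 1 and Lemma 4 now give (i). ∎

## 5. Decomposition of the Cesàro means

In Sections 5 and 6, assume $0<\alpha\le1$.

Fix $n$. Let $\phi$ be the piecewise linear function with $\phi(j/n)=A^\alpha_{n-1-j}/A^\alpha_{n-1}$ for $0\le j<n$, and $\phi=0$ on $[1,\infty)$. The differences $A_k^\alpha-A_{k-1}^\alpha=A_k^{\alpha-1}$ are positive and nonincreasing, and $A^\alpha_{k-1}$ is comparable to $k^\alpha$. So $\phi$ is decreasing and concave on $[0,1]$, with $\phi(0)=1$ and $\phi(1-v)\lesssim v^\alpha$.

For $y>0$ put $g(v)=-\frac d{dv}\phi(v/y)$. This function is nonnegative, has integral $1$, is nondecreasing on $(0,y)$, and vanishes beyond $y$. For $0<\delta\le y$, split $g=g_1+g_2$ with $g_1=g1_{(0,y-\delta)}$. Monotonicity gives $g_1\le\delta^{-1}\int g_2$, and therefore
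$$\int g_2\lesssim(\delta/y)^\alpha,\qquad\operatorname{Var}g_1\lesssim\delta^{-1}(\delta/y)^\alpha.\tag{9}$$
Consequently, for integers $l$ with $|l|y\ge1$,
$$\sum_{h\ge0}\Big|\int_0^1g(h+\xi)e^{-2\pi il\xi}\,d\xi\Big|\lesssim(|l|y)^{-\alpha}.\tag{10}$$
To see this, take $\delta=1/|l|$ and bound the contribution of $g_2$ by its integral. For $g_1$, integrate by parts using the primitive $(1-e^{-2\pi il\xi})/(2\pi il)$, which vanishes at $0$ and $1$.

Let $M_\nu\le n<M_{\nu+1}$, and put $y_t=n/M_{t+1}$. For $t<\nu$ and $y=y_t\ge1$, define
$$w_h=\int_h^{h+1}g,\qquad Y_{t,h}f=\chi_hX_t(\overline{\chi_h}f),\qquad V_{t,n}=\sum_hw_hY_{t,h}.$$
The symbol of $Y_{t,h}$ is $1_{h(j)=h}\,\xi(j)$.

**Proposition 8.** With $L=\lfloor1/y_\nu\rfloor$, there is a controlled operator $C_n$ such that
$$\sigma_n^\alpha=H_{\nu,L}+C_n-\sum_{t<\nu}V_{t,n}.\tag{11}$$

*Proof.* Put $j^{(t)}=M_t\lfloor j/M_t\rfloor$ and telescope:
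$$\phi(j/n)=\phi(j^{(\nu)}/n)+\sum_{t<\nu}\big[\phi(j^{(t)}/n)-\phi(j^{(t+1)}/n)\big].$$

*The terms $t<\nu$.* With $y=y_t$, $h=h(j)$ and $\xi=\xi(j)$, the bracket equals
$$\phi\Big(\frac{h+\xi}y\Big)-\phi\Big(\frac hy\Big)=-w_h\xi+\rho_h(\xi).$$
This identity defines $\rho_h$ on $[0,1]$. It satisfies $\rho_h(0)=\rho_h(1)=0$ and $\rho_h'(\xi)=w_h-g(h+\xi)$. By (10), for $l\ne0$,
$$\sum_h|\widehat{\rho_h}(l)|\lesssim y^{-\alpha}(1+|l|)^{-1-\alpha}.$$
So the Fourier series of $\rho_h$ converges absolutely. The same bound holds for $l=0$, because $\sum_l\widehat{\rho_h}(l)=\rho_h(0)=0$.

By (4), the operator with symbol $\rho_{h(j)}(\xi(j))$ is
$$f\mapsto\sum_{h,l}\widehat{\rho_h}(l)\,\chi_hU_t^l(\overline{\chi_h}f).$$
Since $|\chi_h|=1$, it is $O(y_t^{-\alpha})$-controlled. These constants have bounded sum, because $y_{\nu-1}\ge1$ and $y_{t-1}\ge2y_t$. The term $-w_h\xi$ gives $-V_{t,n}$.

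*The term $t=\nu$.* Here $y=y_\nu<1$, and the symbol is $1_{h=0}\,\phi(\xi/y)$. Let $c(l)$ be the Fourier coefficients of $\phi(\xi/y)$ on $[0,1)$. Then $|c(l)|\le y$, and for $l\neq0$,
$$c(l)=\frac1{2\pi il}\Big(1-\int_0^1g(\xi)e^{-2\pi il\xi}\,d\xi\Big).$$
By (10),
$$\Big|c(l)-\frac{1_{|l|>L}}{2\pi il}\Big|\lesssim y(1+|l|y)^{-1-\alpha}.$$
The right side has bounded sum over $l$.

By the Dirichlet–Jordan theorem, the symmetric Fourier sums converge to $\phi(\xi/y)$ on $(0,1)$ and to $\frac12$ at $0$. The operator is therefore $\frac12E_\nu+\sum_lc(l)U_\nu^l$. This is $H_{\nu,L}$ plus a controlled operator. ∎

## 6. Exponential decay for the operators $V_{t,n}$

For $s\ge1$ put $R=2^s$ and
$$\mathcal V_{t,s}=\{V_{t,n}:R/2\le n/M_{t+1}<R\},\qquad\mathcal V_s=\bigcup_t\mathcal V_{t,s}.$$
For each $n$, the sum in (11) has at most one term for each $s$.

The weights of $V\in\mathcal V_{t,s}$ are nonnegative, have sum $1$, and vanish for $h\ge R$. Since $RM_{t+1}\le M_{t+s+1}$, the symbols show that $V$ and the operators $Y_{t,h}$ with $h<R$ are $\mathcal N_t$-bimodule maps $T$ satisfying
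$$T=T(E_{t+s+1}-E_t)=(E_{t+s+1}-E_t)T.\tag{12}$$
By (9), for $1\le\delta\le y$ we can split $w=w'+w''$ so that
$$\sum_h|w'_h-w'_{h+1}|\lesssim\delta^{-1}(\delta/R)^\alpha,\qquad\sum_h|w''_h|\lesssim(\delta/R)^\alpha.\tag{13}$$

### The $L_2$ bound

We use the Rademacher–Menshov device. Let $\mathcal D_s$ be the set of dyadic integer intervals in $[0,R)$, and put $Q_{t,J}=\sum_{h\in J}Y_{t,h}$. Every initial segment of $[0,R)$ is a disjoint union of at most $s+1$ such intervals.

Taking $\delta=1$ in (13) shows that $w$ has variation $O(R^{-\alpha})$. Summation by parts then gives
$$V=\sum_{J\in\mathcal D_s}\gamma_JQ_{t,J},\qquad\sum_J|\gamma_J|\lesssim sR^{-\alpha}.\tag{14}$$
Each $h<R$ lies in $s+1$ intervals. By (3), for polynomials $z$,
$$\sum_JE_t|Q_{t,J}z|^2\le(s+1)E_t|z|^2,\qquad\sum_JE_t|(Q_{t,J}z)^*|^2\le(s+1)E_t|z^*|^2.\tag{15}$$
Combining (5), (14) and (15),
$$\|\mathcal V_{t,s}f\|_{2,\max}\lesssim s^2R^{-\alpha}\|f\|_2.\tag{16}$$

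### Discretizing the later digits

We claim that there are scalar functions $(v_i)_{i\in I}$ and numbers $|c_{h,i}|\le1$ such that
$$\overline{\chi_h}=\sum_ic_{h,i}v_i\quad(h<R),\qquad|v_i|\le1,\qquad\sum_i|v_i|\le2,\qquad\log(2|I|)\lesssim s^2.\tag{17}$$

Divide the unit circle into $8R^2$ equal arcs. Partition $G$ into at most $(8R^2)^s$ cells, according to which arcs contain $r_{t+1}(x),\dots,r_{t+s}(x)$. For $h<R$, the function $\chi_h$ is a monomial of total degree less than $R$ in these $s$ functions. It therefore oscillates by at most $1/R$ on each cell.

Thus $\overline{\chi_h}$ is a unimodular function constant on cells, plus an error $\eta_h$ with $|\eta_h|\le1/R$. Taking for $(v_i)$ the indicators of the cells together with the $R$ errors proves (17).

It follows that
$$Vf=\sum_i\kappa_{V,i}\,X_t(v_if),\qquad\kappa_{V,i}=\sum_{h<R}w_hc_{h,i}\chi_h.\tag{18}$$
Only the scalar functions $\kappa_{V,i}$ depend on $V\in\mathcal V_{t,s}$.

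**Proposition 9.** $W_1(\mathcal V_s)\lesssim s^42^{-\alpha s/2}$.

*Proof.* Fix $t$ and put $S_i=\max_{N\le R}|\sum_{h<N}c_{h,i}\chi_h|$. By dyadic decomposition and (2),
$$E_{t+1}S_i^2\le(s+1)\sum_{J\in\mathcal D_s}E_{t+1}\Big|\sum_{h\in J}c_{h,i}\chi_h\Big|^2\le(s+1)^2R.$$
Use (13) with $\delta=\sqrt y$, and sum the $w'$ part by parts. This gives
$$\kappa_i:=\max_{V\in\mathcal V_{t,s}}|\kappa_{V,i}|\lesssim R^{-\alpha/2}(1+R^{-1/2}S_i).$$
Hence $E_{t+1}\kappa_i^2\lesssim s^2R^{-\alpha}$.

By (18), every $V\in\mathcal V_{t,s}$ satisfies
$$Vf\prec\sum_i\kappa_i\langle X_t(v_if)\rangle.$$
Each $X_t(v_if)$ is $\mathcal N_{t+1}$-measurable. So Lemma 5(ii), Lemma 7(ii) and (17) give
$$\sum_i\|\kappa_i\langle X_t(v_if)\rangle\|_{1,\infty}\lesssim sR^{-\alpha/2}\sum_i\|v_if\|_1\lesssim sR^{-\alpha/2}\|f\|_1.$$
Lemma 5(i) now yields $W_1(\mathcal V_{t,s})\lesssim s^3R^{-\alpha/2}$. By (16), the same bound holds for $W_2(\mathcal V_{t,s})$.

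In view of (12), Lemma 4 applies when $t$ runs through one residue class modulo $s+1$. Adding the bounds for the $s+1$ classes completes the proof. ∎

**Proposition 10.** For $1<p<\infty$ there is $c=c(\alpha,p)>0$ such that
$$\|\mathcal V_sf\|_{p,\max}\lesssim_ps^32^{-cs}\|f\|_p.$$

*Proof.* We first show that, for fixed $t$,
$$\|\mathcal V_{t,s}f\|_{p,\max}\lesssim_ps^22^{-cs}\|f\|_p.\tag{19}$$
For $p=2$ this is (16).

Let $p>2$ and $p_1=2p/\alpha$. Each $V$ is a convex combination of the $R$ operators $Y_{t,h}$. By (5) and Lemma 7(ii), the maximal bound on $L_{p_1}$ is $\lesssim_pR^{1/p_1}$. Interpolate with (16), using (T4). The weight of $L_2$ in this interpolation is at least $1/p$, so (19) holds with $c=\alpha/(2p)$.

Let $p<2$ and $p_0=1+(p-1)/(2s^2)$. We have $|\kappa_{V,i}|\le1$. So (18), Lemma 7(ii), Hölder's inequality and (17) give
$$\|\mathcal V_{t,s}f\|_{p_0,\max}\lesssim_ps^2\sum_i\|v_if\|_{p_0}\le s^2|I|^{1-1/p_0}\Big(\sum_i\|v_if\|_{p_0}^{p_0}\Big)^{1/p_0}\lesssim s^2\|f\|_{p_0}.$$
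Interpolate with (16). Since $p_0\le(1+p)/2$, the weight of $L_2$ is bounded below independently of $s$. This proves (19), and we may take $c\le\alpha$.

Now let $(t_k)$ enumerate a residue class modulo $s+1$, and put $\Delta_k=E_{t_{k+1}}-E_{t_k}$. It suffices to prove the bound (19) for $\bigcup_k\mathcal V_{t_k,s}$. Passing to finite subfamilies, we may assume that $f$ is a polynomial.

For $p\ge2$, use (5), (12), (19) and the inequality $(\sum\|\Delta_kf\|_p^p)^{1/p}\le2\|f\|_p$. The last inequality follows by interpolation between $p=2$ and $p=\infty$.

For $p<2$, use (T5) to write $\Delta_kf=a_k+b_k+c_k$, with all three quantities there $\lesssim_p\|f\|_p$. The families $\mathcal V_{t_k,s}a_k$ are handled by (5) and (19).

For the $b_k$, take independent signs $\varepsilon_{k,J}$ and put
$$z_k=\sum_{J\in\mathcal D_s}\varepsilon_{k,J}Q_{t_k,J}b_k.$$
By (12), these are martingale differences for the filtration whose $k$-th algebra is generated by $\mathcal N_{t_k}$ and the signs $\varepsilon_{k',J}$ with $k'<k$. By (15), $\mathcal E_k|z_k|^2\le(s+1)E_{t_k}|b_k|^2$. Hence (6) and (T5) give
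$$\|(Q_{t_k,J}b_k)_{k,J}\|_{p,\max}\lesssim_p\Big\|\sum z_k\Big\|_p\lesssim_p\sqrt s\,\|f\|_p.$$
By (14), $\|\bigcup_k\mathcal V_{t_k,s}b_k\|_{p,\max}\lesssim_ps^2R^{-\alpha}\|f\|_p$. The $c_k$ are handled in the same way, using the second inequality in (15). ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** For $\alpha>1$,
$$\sigma_n^\alpha=\frac1{A^\alpha_{n-1}}\sum_{k=1}^nkA^{\alpha-2}_{n-k}\,\sigma^1_k$$
is a convex combination of Fejér means. So for the maximal inequalities we may assume $\alpha\le1$ and use (11).

*(a)* Lemmas 6 and 7(i) handle $C_n$ and $H_{\nu,L}$. For each $s$, apply Proposition 9 at level $\lambda/s^2$, and let $e$ be the intersection of the resulting projections. Then, for all $n$,
$$\Big\|e\Big(\sum_{t<\nu}V_{t,n}f\Big)e\Big\|_\infty\le2\lambda,\qquad\operatorname{Tr}(1-e)\lesssim\sum_ss^62^{-\alpha s/2}\frac{\|f\|_1}\lambda\lesssim\frac{\|f\|_1}\lambda.$$
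Intersect the three projections and rescale $\lambda$.

*(b)* By Lemma 7(iv), we can rewrite (11) as
$$\sigma_n^\alpha f=C_n'f+C_n''Hf-\sum_{t<\nu}V_{t,n}f,\tag{20}$$
with $C'_n$ and $C''_n$ controlled. Apply Lemma 6 and Lemma 7(iii) to the first two terms. For the last term, sum Proposition 10 over $s$.

*(c)* We first show that $(\sigma_n^\alpha)$ satisfies the one-sided estimate (8). For the first two terms of (20) this follows from Lemma 6. For the last term put
$$b=\sum_s2^{-\alpha s}\sum_t\sum_{J\in\mathcal D_s}|Q_{t,J}f|^2.$$
By (12) and (15), $\|b\|_1\le\sum_s(s+1)^22^{-\alpha s}\|f\|_2^2\lesssim\|f\|_2^2$. Let $e=1_{[0,\lambda^2]}(b)$. Then $\|(Q_{t,J}f)e\|_\infty\le2^{\alpha s/2}\lambda$ for $J\in\mathcal D_s$. By (14), $\|(Vf)e\|_\infty\lesssim s2^{-\alpha s/2}\lambda$ for $V\in\mathcal V_s$. This is summable in $s$, which proves the one-sided estimate.

Now let $f\in L_p$ and $\varepsilon>0$. Choose polynomials $P_k$ with coefficients in $\mathcal M\cap L_1(\mathcal M)$ and $\|f-P_k\|_p\le\varepsilon4^{-k}$. For each $k$, $\sigma_n^\alpha P_k\to P_k$ in operator norm.

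By (a) or (b), the family $(\sigma_n^\alpha-\mathrm{id})_n$ has weak type $(p,p)$. Apply this to $f-P_k$ at level $2^{-k}$, and intersect the projections over $k$. The result $e$ satisfies $\operatorname{Tr}(1-e)\lesssim_p\varepsilon^p$ and
$$\limsup_n\|e(\sigma_n^\alpha f-f)e\|_\infty\le2^{-k}\quad\text{for every }k.$$
This is b.a.u. convergence. For $p=2$, the same argument with the one-sided estimate gives a.u. convergence. ∎

Corollary 2 is the case $\mathcal M=\mathbb C$.

**General groups.** An infinite compact metrizable totally disconnected abelian group $K$ has open subgroups $K=K_0\supset K_1\supset\cdots$ with trivial intersection and cyclic quotients $K_k/K_{k+1}$ of orders $m_k\ge2$. Let $r_k$ be a character of $K$ that is trivial on $K_{k+1}$ and whose restriction to $K_k$ has order $m_k$. Choose $g_k\in K_k$ with $r_k(g_k)=e^{2\pi i/m_k}$.

The map $x\mapsto\sum x_kg_k$, with $0\le x_k<m_k$, is a measure-preserving homeomorphism from $G$ onto $K$. It puts the $r_k$ in the form (1). So Theorem 1 applies to the characters $\psi_j=\prod r_k^{j_k}$ of $K$.

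**Proof of Corollary 3.** Put $f(g)=\beta_g(x)$. Then $\|f\|_p=\|x\|_p$ and $(\sigma_n^\alpha f)(g)=\beta_g(\sigma_n^\alpha x)$.

Given a projection $e$ from (a) or (c), choose $g$ at which the countably many operator norm bounds hold and $\tau(1-e(g))\le\operatorname{Tr}(1-e)$. Then $\beta_{-g}(e(g))$ works for $x$. Given a majorant $a$ from (b), choose $g$ in the same way with $\|a(g)\|_p\le\|a\|_p$, and use $\beta_{-g}(a(g))$.

For the hyperfinite factor $\bigotimes_k\mathbb M_{m_k}$, take $K=\prod_k\mathbb Z_{m_k}^2$. Its action is given on the noncommutative Vilenkin system $(\mathsf W_j)$ of [1, §3] by $\beta_g(\mathsf W_j)=\psi_j(g)\mathsf W_j$. This is a product of conjugations by clock and shift matrices, so it preserves the trace. ∎

## 8. Limits of the theorem

**The order $\alpha$ must be positive.** For $\alpha=0$ the means are the partial sums, and there are integrable functions whose Walsh–Fourier series diverge almost everywhere.

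**Part (b) fails for $p=\infty$ when $m$ is unbounded.** On functions of $x_t$ alone, $\sigma^1_{M_{t+1}}=\mathrm{id}-X_t$. For $0<l<m_t$, the coefficient of $U_t^l$ in $X_t$ has modulus $(2m_t\sin(\pi l/m_t))^{-1}$. So $\|X_t\|_{\infty\to\infty}\gtrsim\log m_t$, which is Price's phenomenon [15].

**Part (a) fails for general unbounded Vilenkin-like systems.** The axioms in [1] allow any reordering of the nonconstant characters of each $\mathbb Z_{m_t}$. Take $m_t=2N_t+1\to\infty$. For a set $S_t\subset\{1,\dots,N_t\}$, interchange the frequencies $a$ and $a+N_t$ for all $a\in S_t$.

Let $f_t=\sum_{a=1}^{N_t}e^{2\pi iax_t/m_t}$, so that $\|f_t\|_{3/2}\lesssim N_t^{1/3}$. The reordering changes $\sigma^1_{M_{t+1}}f_t$ by
$$-\frac{N_t}{m_t}\sum_{a\in S_t}e^{2\pi iax_t/m_t}.$$
By Khintchine's inequality, $S_t$ can be chosen so that this change has $L_{3/2}$ norm $\gtrsim N_t^{1/2}$. The original means are uniformly bounded on $L_{3/2}$, so the reordered ones are not. Since the reordered means are $L_2$-contractions, Marcinkiewicz interpolation shows that they are not uniformly of weak type $(1,1)$.
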